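\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ii}{\mathbf i}
\newcommand{\cC}{\mathcal C}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[The quasi-periodically driven Anderson model]{Absence of Diffusion for the Anderson Model under Extended Quasi-periodic Driving}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a weak quasi-periodic drive acting on every site of the $1D$ Anderson model does not restore diffusion. For any strength of the disorder, any number of frequencies and every Diophantine frequency vector, a smooth drive of small amplitude $\epsilon$ spreads wave packets at most like $|t|^{\epsilon^c}$, for all times.
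\end{abstract}

\maketitle

\section{Introduction}

The Anderson model \cite{And58} describes a quantum particle in a frozen random medium. In one dimension it is the operator on $\ell^2(\Z)$ given by
\[
(h\psi)_x=\psi_{x-1}+\psi_{x+1}+v_x\psi_x .
\]
Throughout the paper the $v_x$ are i.i.d., with a bounded density supported in an interval $[-M,M]$. The disorder may be arbitrarily weak. It has been known since the works of Goldsheid-Molchanov-Pastur \cite{GMP77} and Kunz-Souillard \cite{KS80} that $1D$ random media are insulators: for $h$, all the moments of an initially localized wave packet stay bounded in time.

This is an interference effect, and it is fragile when the medium depends on time. Schenker \cite{Sch15} showed that adding a suitable Markovian potential, however weak, produces diffusion. We are interested in the coherent counterpart of such a noise, namely
\begin{equation}\label{eq}
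\ii\dot\psi=H(\theta+\omega t)\psi,\qquad H(\theta)=h+\epsilon W(\theta),\qquad \theta\in\T^\nu,\ \omega\in\R^\nu,
\end{equation}
where $W(\theta)$ is local but \emph{does not decay in space}.

Equation \eqref{eq} has been debated in the physics literature. Hatami-Danieli-Bodyfelt-Flach \cite{HDBF16} argued that localization persists for every finite $\nu$. Yamada-Ikeda \cite{YI20,YI22} found numerically that for $\nu\geq3$ there is a transition to a delocalized phase at a critical amplitude. Both pictures contain an insulating phase at small $\epsilon$. However, a simulation cannot distinguish such a phase from diffusion with a very small diffusion constant.

The first rigorous results concern drives that are localized in space. At large disorder on $\Z^d$, Soffer-Wang \cite{SW03} proved that the quasi-energy spectrum is pure point for periodic drives of this kind. Bourgain-Wang \cite{BW04} treated quasi-periodic ones, with large probability and for a set of frequencies of large measure. Later, Ducatez-Huveneers \cite{DH17} proved localization at large disorder for drives acting on every site, in the periodic case $\nu=1$.

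These restrictions have a common origin. After Fourier transform in $\theta$, equation \eqref{eq} becomes a static problem on $\Z\times\Z^\nu$ with potential $v_x+n\cdot\omega$. If $\nu=1$, only finitely many $n$ are relevant at a given quasi-energy. If $\nu\geq2$ there are infinitely many, and they all share the same random variables. Every resonant stretch of the potential then becomes an unbounded tube. Unless $W$ decays, the tubes in which perturbation theory fails have positive density along $\Z$. To our knowledge, the following question has remained open even at large disorder.

\begin{prob}\label{prob}
Let $\nu\geq2$. Is there a range of amplitudes $\epsilon>0$ in which an extended quasi-periodic drive fails to restore diffusion?
\end{prob}

We show that the answer is yes, for every $\nu$ and at every disorder. We assume that for some $\gamma,\tau>0$,
\begin{equation}\label{dc}
|n\cdot\omega|\geq\gamma|n|^{-\tau}\qquad\text{for all } 0\neq n\in\Z^\nu .
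\end{equation}
The matrix $W(\theta)$ is Hermitian, with $W_{xy}=0$ for $|x-y|>1$. The entry $W_{xy}$ is a function of $\theta$ that may also depend on $(v_x,v_y)$. For such a function $f=\sum_n\hat f(n)e^{\ii n\cdot\theta}$ we put
\[
|f|_s=\sum_{n\in\Z^\nu}(1+|n|)^s\big(\sup|\hat f(n)|+\Lip \hat f(n)\big),
\]
where the supremum and the Lipschitz constant refer to $(v_x,v_y)\in[-M,M]^2$. No translation invariance is required. For instance, $W$ may be a modulation $v_x\sum_{j=1}^\nu\cos(\theta_j+\phi_{x,j})$ of the random potential, with arbitrary fixed phases. We write $U(t;\theta)$ for the propagator of \eqref{eq} from time $0$ to time $t$, and $\chi_S$ for the projection onto $\ell^2(S)$.

\begin{thm}\label{main}
There are $s,c>0$, depending only on $\nu,\tau,M$, and $\epsilon_*>0$, depending also on $\gamma$ and on the law of $v_0$, with the following property. Assume \eqref{dc}, $\sup_{x,y}|W_{xy}|_s\leq1$ and $0<\epsilon<\epsilon_*$. Then for all integers $R\geq R_0(\epsilon)$,
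\begin{equation}\label{cone}
\EE\ \sup_{\theta\in\T^\nu}\ \sup_{|t|^{\epsilon^c}\leq R}\big\|\chi_{\{|x|>2R\}}\,U(t;\theta)\,\chi_{\{|x|\leq R\}}\big\|\leq e^{-\sqrt R}.
\end{equation}
Moreover, for every $p>0$ there is a random constant $C_p$ with $\EE\, C_p<\infty$ such that all solutions of \eqref{eq} satisfy, for all $\theta\in\T^\nu$ and $t\in\R$,
\begin{equation}\label{mom}
\sum_{x\in\Z}|x|^p|\psi_x(t)|^2\leq C_p\,(1+|t|)^{p\epsilon^c}\sum_{x\in\Z}(1+|x|)^p|\psi_x(0)|^2 .
\end{equation}
\end{thm}

A driving potential of any size is also covered, provided it oscillates fast enough.

\begin{cor}\label{fast}
Assume \eqref{dc}. Let $w_x(\theta)$, $x\in\Z$, be real functions of mean zero in $\theta$, possibly depending on $v_x$, with $|w_x|_{s+\tau}<\infty$ and $|w_x-w_{x+1}|_{s+\tau}\leq A$. If $\Omega\geq1$ and $0<\epsilon:=2A/(\gamma\Omega)<\epsilon_*$, then \eqref{cone} and \eqref{mom} hold for
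\[
\ii\dot\psi_x=(h\psi)_x+w_x(\theta+\Omega\omega t)\psi_x .
\]
This includes a uniform alternating electric field $w_x(\theta)=xF(\theta)$.
\end{cor}

The proof also shows that any remaining transport is due to rare configurations. It disappears completely after a change of the law of $v$ that costs little entropy.

\begin{cor}\label{ent}
In the setting of Theorem \ref{main}, assume that $W_{x+1,y+1}$ and $W_{xy}$ are the same function for all $x,y$. Let $\ell=\lceil\epsilon^{-c}\rceil$. There is a shift invariant law on $[-M,M]^\Z$, with relative entropy at most $4\epsilon^{3c}$ per site with respect to the i.i.d. law, under which almost surely
\[
\sup_{\theta,t}|U(t;\theta)_{xy}|\leq\ell^4e^{-|x-y|/\ell}\qquad\text{for all }x,y\in\Z .
\]
\end{cor}

\begin{rem}
\begin{itemize}
\item[]
\item By \eqref{mom} with $p=2$, the diffusion constant vanishes, both almost surely and in the mean, as soon as $\epsilon<\epsilon_*$ and $\epsilon^c<1/2$. This settles Problem \ref{prob}. In particular, the threshold amplitude for diffusion is positive for every number of frequencies.
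\item The frequency is not used as a parameter. The theorem holds for every $\omega$ satisfying \eqref{dc}, with uniform constants.
\item For the i.i.d. law we do not prove that the moments are bounded, or that the quasi-energy spectrum is pure point. We do not know whether these stronger properties hold for large $\nu$.
\end{itemize}
\end{rem}

Let us describe the proof. We do not attempt to analyze the resonant tubes. We look instead for intervals that contain no resonance of any order, and use them as barriers. An interval of length $L$ has this property with probability at least $e^{-4L/\ell^3}$, and it then takes a time of order $e^{L/2\ell}$ to cross. The ratio of the two rates gives the exponent. Barriers built from local normal forms were used for the nonlinear random Schr\"odinger equation by Bourgain-Wang \cite{BW07} and Wang-Zhang \cite{WZ09}. Our weighted $\ell^1$-norm, which carries along the dependence on the potential, is of the type used by Cong-Shi-Zhang \cite{CSZ21}. The deduction of subdiffusion from exponentially rare insulating regions is the Griffiths argument of \cite{AGKMD15}. It was made rigorous for static, strongly disordered spin chains by De Roeck-Giacomin-Huveneers-Pro\'sniak \cite{DGHP24}.

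The main difficulty here is that $h$ is not close to a diagonal operator with independent entries. We deal with it as follows.
\begin{itemize}
\item[(1)] We reveal the potential in two stages. Its values up to precision $\epsilon$ determine a localized basis in which $H$ is almost diagonal. This basis is then frozen, and the remaining digits of the potential serve as independent parameters in a reducibility scheme of the usual kind \cite{BG01,BBM14}.
\item[(2)] These parameters must move the differences of the eigenvalues. This follows from the fact that two eigenfunctions cannot have the same modulus on ten consecutive sites, unless the potential lies on an explicit algebraic hypersurface. The idea is close to Klopp's decorrelation estimates \cite{Klo11}.
\item[(3)] The scheme is defined for resonant parameters as well. Each small divisor condition then essentially involves only logarithmically many sites, and the Lov\'asz local lemma bounds from below the probability that all of them hold.
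\end{itemize}

In \S2 we introduce the norms and the localized basis. The normal form is constructed in \S3, and the probability that it applies is estimated in \S4. The theorem and its corollaries are proved in \S5.

\section{Structure of the driven Hamiltonian}

Let $m\geq2$ be the exponent defined in \eqref{defm} below, which depends only on $M$. We fix
\begin{equation}\label{par}
s=10^4(m+\nu+\tau+10),\qquad c=\frac{200}{s},\qquad \ell=\lceil\epsilon^{-c}\rceil,\qquad \eta=\ell^{-m},
\end{equation}
and, for $k\geq0$,
\begin{equation}\label{park}
\epsilon_0=\epsilon^{9/10},\qquad\epsilon_{k+1}=\epsilon_k^{3/2},\qquad\delta_k=\epsilon_k^{1/10},\qquad K_k=\epsilon_k^{-2/s}.
\end{equation}
Constants $C$ depend only on $\nu,\gamma,\tau$ and the law of $v_0$, and $\epsilon$ is always taken small in terms of these data. The choice of $s$ gives
\begin{equation}\label{room}
\ell^{\,m+\nu+20}\leq\epsilon^{-1/20}.
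\end{equation}

In \S\S2--4, $\Lambda\subset\Z$ is a finite interval with $|\Lambda|\geq\ell$, and $v=(v_y)_{y\in\Lambda}$. We write $h_J$, $H_J$ for the restrictions of $h$, $H$ to an interval $J$, and $U_J$ for the propagator of $H_J$. They depend only on the potential in $J$. The spectrum of $h_J$ is simple. Eigenvectors are always real, normalized, and extended by zero outside $J$.

Partition $[-M,M]$ into at most $C/\epsilon$ intervals of length at most $\epsilon$. A \emph{cell} is a product $\cC=\prod_{y\in\Lambda}I_y$ of such intervals.

\subsection{The norms}
Fix a cell $\cC$. For a function $f$ on $\cC$, let $\Lip_yf$ be its Lipschitz constant in the variable $v_y$, uniformly in the other variables. For $x,x'\in\Lambda$ set
\[
[f]_{x,x'}=e^{|x-x'|/\ell}\sup_{\cC}|f|+\epsilon\sum_{y\in\Lambda}e^{d(x,x',y)/\ell}\Lip_yf,
\]
where $d(x,x',y)$ is the diameter of $\{x,x',y\}$.

We use finite matrices in which each row or column index $a$ has a position $x_a\in\Lambda$. A site of $\Lambda$ is its own position.

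\begin{defn}
Let $X(\theta)=\sum_nX(n)e^{\ii n\cdot\theta}$ be such a matrix, depending on $v\in\cC$. For $r\in\{0,s\}$, define
\[
\|X\|_r=\max_a\sum_{b,n}\langle n,a,b\rangle^r\,[X_{ab}(n)]_{x_a,x_b},\qquad\langle n,a,b\rangle=1+|n|+\frac{|x_a-x_b|}{\ell}.
\]
\end{defn}

\begin{prop}\label{alg}
We have $\|XY\|_r\leq\|X\|_r\|Y\|_r$ and
\begin{equation}\label{tame}
\|X_1\cdots X_j\|_s\leq j^s\sum_{i=1}^j\|X_i\|_s\prod_{i'\neq i}\|X_{i'}\|_0 .
\end{equation}
If $X(\theta)$ is Hermitian, its operator norm is at most $\|X\|_0$.
\end{prop}

\begin{proof}
The function $d$ is $1$-Lipschitz in each argument, and
\[
\Lip_y(fg)\leq\Lip_yf\cdot\sup|g|+\sup|f|\cdot\Lip_yg .
\]
Hence $[fg]_{x,x''}\leq[f]_{x,x'}[g]_{x',x''}$. In a product of $j$ matrices, the weight $\langle n,a,b\rangle$ of a term is at most the product of the weights of its factors, and also at most $j$ times the largest of them. This gives the two inequalities. The last assertion is Schur's test.
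\end{proof}

\subsection{Regular potentials}
We use two classical facts about the static model. There are $C,\mu>0$ such that, for every finite interval $J\subset\Z$, all $x,y\in J$ and every interval $I\subset\R$,
\begin{gather}
\EE\sum_{u\text{ eigenvector of }h_J}|u_xu_y|\leq Ce^{-\mu|x-y|},\label{ks}\\
\PP(h_J\text{ has at least two eigenvalues in }I)\leq C|I|^2|J|^2.\label{minami}
\end{gather}
The sum in \eqref{ks} runs over an eigenbasis. This is the Kunz-Souillard bound \cite{KS80} (see also \cite[Ch.~12]{AW15}), and \eqref{minami} is Minami's estimate \cite{Min96}.

\begin{defn}\label{reg}
A \emph{window} is an interval $J\subset\Lambda$ with $\ell\leq|J|\leq2\ell^2$. The potential $v$ is \emph{regular} if the following hold for every window $J$ and all eigenpairs $(E,u)$, $(E',u')$ of $h_J$ with $E\neq E'$:
\begin{itemize}
\item[(R1)] $|u_xu_y|\leq e^{-\mu\ell/2}$ whenever $|x-y|\geq\ell$;
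\item[(R2)] $|E-E'|\geq\ell^{-20}$;
\item[(R3)] $\max_y|u_y^2-(u'_y)^2|\geq\eta$;
\item[(R4)] $|E-E'+n\cdot\omega|\geq2\delta_0$ for all $|n|\leq\ell$;
\item[(R5)] for each $y\in J$, the interval of the partition containing $v_y$ has probability at least $\epsilon^2$.
\end{itemize}
A cell is \emph{regular} if it contains a regular potential.
\end{defn}

\subsection{A localized basis}
Let $\cC$ be a regular cell, and fix a regular $v^0\in\cC$. We write $h^0$ for $h$ with the potential $v^0$. A quantity is called \emph{negligible} if it is bounded by $C\ell^Ce^{-\mu\ell/2}$. Such a quantity is smaller than any fixed power of $\epsilon$.

\begin{prop}\label{basis}
There are a real orthonormal basis $(\varphi_a)$ of $\ell^2(\Lambda)$, positions $x_a\in\Lambda$ and real numbers $E_a$ with the following properties. Let $\Phi$ be the matrix with columns $\varphi_a$, regarded as a constant function of $\theta$ and $v\in\cC$.
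\begin{itemize}
\item[(i)] Each site is the position of at most $9\ell$ indices, and $\|\Phi\|_s\|\Phi^*\|_s\leq C\ell^3$.
\item[(ii)] $\|\Phi^*h^0_\Lambda\Phi-\diag(E_a)\|_s$ is negligible.
\item[(iii)] If $a\neq b$, $|x_a-x_b|\leq\ell^2$ and $|n|\leq\ell$, then $|E_a-E_b+n\cdot\omega|\geq\frac32\delta_0$.
\item[(iv)] If $a\neq b$, there is a site $y=y(a,b)$ within distance $2\ell$ of $\{x_a,x_b\}$ such that $|\varphi_a(y)^2-\varphi_b(y)^2|\geq\eta/2$.
\end{itemize}
\end{prop}

\begin{proof}
For $z\in\Lambda$ let $J_z=\Lambda\cap[z-4\ell,z+4\ell]$, which is a window. Fix an eigenbasis of $h^0_{J_z}$. For each $u$ in it choose a point where $|u|$ is maximal, and call it the center of $u$. By (R1), $u$ is negligible at distance $\ell$ or more from its center. Let $\mathcal F_z$ consist of the truncations $f=\chi_{[z-2\ell,z+2\ell]}u$ of those $u$ whose center is within distance $\ell$ of $z$. We give $f$ the position $z$, and let $E_f$ be the eigenvalue of $u$.

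The norm $\|f-u\|$ is negligible. Hence so is $\|(h^0_J-E_f)f\|$ for every interval $J$ with $J_z\subset J\subset\Lambda$. If $J$ is a window, (R2) and the spectral theorem give:
\begin{equation}\label{near}
(E_f,f)\text{ differs negligibly from an eigenpair of }h^0_J .
\end{equation}
Let $f,f'$ have positions $z,z'$. If $|z-z'|>4\ell$, their supports are disjoint. If $|z-z'|\leq\ell^2$, we can apply \eqref{near} to both, with $J$ the convex hull of $J_z\cup J_{z'}$. In all cases, either $\langle f,f'\rangle$ is negligible, or one of $\|f\pm f'\|$ is negligible.

Choose a maximal subfamily $(f_a)$ of the disjoint union of the $\mathcal F_z$ such that $|\langle f_a,f_b\rangle|\leq1/2$ for $a\neq b$. Let $x_a$, $E_a$ be the position and the energy of $f_a$, and let $F$ be the matrix with columns $f_a$. Since $|\mathcal F_z|\leq9\ell$, we have $\|F\|_s\leq C\ell^2$ and $\|F^*\|_s\leq C\ell$. The entries of
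\[
F^*F-1\qquad\text{and}\qquad F^*h^0_\Lambda F-\diag(E_a)
\]
are negligible, and they vanish for $|x_a-x_b|>4\ell+1$. So both matrices are negligible in $\|\cdot\|_s$.

We claim that $F$ is onto. Expand the unit vector at $z$ in the eigenbasis of $h^0_{J_z}$, as $e_z=\sum_uu_zu$. If the center of $u$ is farther than $\ell$ from $z$, then $u_z$ is negligible. Otherwise, by maximality, $u$ differs negligibly from some $\pm f_a$ with $|x_a-z|\leq4\ell$. Therefore $e_z-r_z$ lies in the range of $F$, for a negligible vector $r_z$ supported within distance $6\ell$ of $z$. By Schur's test, the matrix with columns $r_z$ has norm less than $1$. This proves the claim.

It follows that $\Phi=F(F^*F)^{-1/2}$ is real and unitary. By Proposition \ref{alg} and the binomial series, $\|(F^*F)^{-1/2}-1\|_s$ is negligible. This proves (i) and (ii), and shows that all entries of $\Phi-F$ are negligible.

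Let $a\neq b$. If $|x_a-x_b|\leq\ell^2$, then \eqref{near} associates with $f_a$ and $f_b$ two eigenpairs of the same window. Their eigenvalues are different, because $|\langle f_a,f_b\rangle|\leq1/2$. Thus (R4) gives (iii), and (R3) gives the inequality in (iv) at some site $y$. If $|x_a-x_b|>\ell^2$, that inequality holds at a site where $f_a(y)^2\geq1/(5\ell)$, since $f_b$ vanishes there. In both cases $\varphi_a(y)$ and $\varphi_b(y)$ are not both negligible, so $y$ is within distance $2\ell$ of $\{x_a,x_b\}$.
\end{proof}

Now let $v\in\cC$ be arbitrary. We have $H_\Lambda=h^0_\Lambda+\diag(v-v^0)+\epsilon W_\Lambda$, where $\|\diag(v-v^0)\|_s\leq2\epsilon$ and $\|W_\Lambda\|_s\leq C$. By Proposition \ref{basis} and \eqref{room},
\begin{equation}\label{start}
\|\Phi^*H_\Lambda\Phi-\diag(E_a)\|_s\leq C\ell^3\epsilon\leq\epsilon_0 .
\end{equation}
Write $\Phi^*H_\Lambda\Phi=D_0+P_0$, where $D_0=\diag(\lambda_a^{(0)})$ is the diagonal part of the average over $\theta$. Explicitly, with $\overline W_\Lambda$ the average of $W_\Lambda$,
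\begin{equation}\label{lam0}
\lambda^{(0)}_a(v)=\langle\varphi_a,h^0_\Lambda\varphi_a\rangle+\sum_{y\in\Lambda}\varphi_a(y)^2(v_y-v^0_y)+\epsilon\langle\varphi_a,\overline W_\Lambda\varphi_a\rangle .
\end{equation}

\section{Construction and estimates of the unitary transformations}

In this section the regular cell $\cC$ and the basis $(\varphi_a)$ are fixed.

\subsection{One step of the normal form}
Suppose that $D_k=\diag(\lambda^{(k)}_a)$ is real and independent of $\theta$, and that $P_k(\theta)$ is Hermitian with $(P_k)_{aa}(0)=0$ for all $a$. Here, as before, $X_{ab}(n)$ denotes a Fourier coefficient. The divisors are
\[
\Delta^{(k)}_{ab}(n)=\lambda_a^{(k)}-\lambda_b^{(k)}+n\cdot\omega .
\]

\begin{defn}[\textbf{Non-resonant condition}]
A potential $v\in\cC$ is \emph{$k$-nonresonant} if $|\Delta^{(k)}_{ab}(n)|\geq\delta_k$ whenever $\langle n,a,b\rangle\leq K_k$, except when $a=b$ and $n=0$.
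\end{defn}

Split $P_k=P_k^{\leq}+P_k^{>}$, where $P_k^{\leq}$ contains the coefficients with $\langle n,a,b\rangle\leq K_k$. The function
\[
g_k(t)=\frac{t}{\max(t^2,\delta_k^2)}
\]
is odd, is bounded by $\delta_k^{-1}$, has Lipschitz constant $\delta_k^{-2}$, and equals $1/t$ for $|t|\geq\delta_k$. For \emph{all} $v\in\cC$, define
\begin{gather}
(A_k)_{ab}(n)=-g_k\big(\Delta^{(k)}_{ab}(n)\big)\,(P^{\leq}_k)_{ab}(n),\label{defA}\\
G_k=P_k^>+\sum_{j\geq1}\mathcal L^j\Big(\frac{P_k}{j!}-\frac{P_k^{\leq}}{(j+1)!}\Big),\qquad\mathcal LX=XA_k-A_kX.\label{defG}
\end{gather}
Since $g_k$ is odd, $A_k(\theta)$ is an anti-Hermitian trigonometric polynomial, and $G_k(\theta)$ is Hermitian. Let $D_{k+1}-D_k$ be the diagonal part of the average of $G_k$, and let $P_{k+1}$ be the rest of $G_k$.

\begin{lem}\label{step}
Assume that $[\lambda_a^{(k)}-E_a]_{x_a,x_a}\leq1$ for all $a$, that $\|P_k\|_0\leq\epsilon_k$, and that $\|P_k\|_s\leq1$. Then
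\begin{equation}\label{stepest}
\|A_k\|_0\leq3\epsilon_k^{4/5},\qquad\|G_k\|_0\leq\epsilon_{k+1},\qquad\|G_k\|_s\leq(1+C\epsilon_k^{4/5})\|P_k\|_s .
\end{equation}
If $v$ is $k$-nonresonant, the substitution $\phi=e^{A_k(\theta+\omega t)}\phi'$ turns the Schr\"odinger equation for $D_k+P_k$ into the one for $D_{k+1}+P_{k+1}$.
\end{lem}

\begin{proof}
Since $d(x_a,x_b,y)\leq|x_a-x_b|+|x_a-y|$, the first assumption gives
\[
\epsilon\sum_ye^{d(x_a,x_b,y)/\ell}\Lip_y\lambda_a^{(k)}\leq e^{|x_a-x_b|/\ell},
\]
and the same holds for $\lambda_b^{(k)}$. Consequently, for every function $f$ on $\cC$,
\[
\big[g_k(\Delta^{(k)}_{ab}(n))f\big]_{x_a,x_b}\leq(\delta_k^{-1}+2\delta_k^{-2})[f]_{x_a,x_b}.
\]
Thus $\|A_k\|_r\leq3\delta_k^{-2}\|P_k\|_r$ for $r=0,s$, and the first bound follows. Applying Proposition \ref{alg} to \eqref{defG}, we get
\begin{align*}
\|G_k\|_0&\leq K_k^{-s}\|P_k\|_s+C\|A_k\|_0\|P_k\|_0\leq\epsilon_k^2+C\epsilon_k^{9/5}\leq\epsilon_{k+1},\\
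\|G_k\|_s&\leq\|P_k\|_s+C\|A_k\|_0\|P_k\|_s+C\|A_k\|_s\|P_k\|_0\leq(1+C\epsilon_k^{4/5})\|P_k\|_s .
\end{align*}

Let $\mathcal K=-\ii\omega\cdot\partial_\theta+D_k$. The commutator $\mathcal{LK}$ is multiplication by the matrix with coefficients $\Delta^{(k)}_{ab}(n)(A_k)_{ab}(n)$. If $v$ is $k$-nonresonant, this matrix is $-P_k^{\leq}$. Taylor's formula then gives
\[
e^{-A_k}(\mathcal K+P_k)e^{A_k}=\mathcal K-\sum_{j\geq0}\frac{\mathcal L^jP_k^{\leq}}{(j+1)!}+\sum_{j\geq0}\frac{\mathcal L^jP_k}{j!}=\mathcal K+G_k ,
\]
which is the last assertion.
\end{proof}

\subsection{The iteration}

\begin{lem}\label{iter}
The matrices $D_k,P_k,A_k$ are defined on all of $\cC$ for every $k\geq0$. They satisfy \eqref{stepest} and
\begin{equation}\label{iterest}
\|P_k\|_0\leq\epsilon_k,\qquad[\lambda_a^{(k)}-E_a]_{x_a,x_a}\leq2\epsilon_0 .
\end{equation}
Moreover, let $a\neq b$, and let $v,v'\in\cC$ differ only at the site $y=y(a,b)$. Then for all $k$ and $n$,
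\begin{equation}\label{trans}
\big|\Delta_{ab}^{(k)}(n)(v)-\Delta_{ab}^{(k)}(n)(v')\big|\geq\frac\eta4\,|v_y-v'_y| .
\end{equation}
\end{lem}

\begin{proof}
For $k=0$, the assumptions of Lemma \ref{step} and \eqref{iterest} follow from \eqref{start}. If they hold at all steps before $k$, then \eqref{stepest} gives $\|P_k\|_0\leq\epsilon_k$,
\[
\|P_k\|_s\leq\epsilon_0\prod_{j\geq0}(1+C\epsilon_j^{4/5})\leq1,\qquad[\lambda_a^{(k)}-\lambda_a^{(0)}]_{x_a,x_a}\leq\sum_{j\geq1}\epsilon_j\leq2\epsilon_1 .
\]
So they hold at step $k$.

The last inequality implies $\Lip_y(\lambda_a^{(k)}-\lambda_a^{(0)})\leq2\epsilon_1/\epsilon=2\epsilon^{7/20}$. At most five entries of $W$ depend on $v_y$, so the last term of \eqref{lam0} has $\Lip_y\leq C\epsilon$. By Proposition \ref{basis}(iv), the left side of \eqref{trans} is therefore at least
\[
\big(\eta/2-C\epsilon-4\epsilon^{7/20}\big)|v_y-v'_y| .
\]
We conclude by \eqref{room}.
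\end{proof}

\subsection{The normal form theorem}

\begin{defn}
The interval $\Lambda$ is a \emph{barrier} for the potential $v$ if
\begin{equation}\label{bar}
\sup_{\theta\in\T^\nu,\,t\in\R}|U_\Lambda(t;\theta)_{xy}|\leq\ell^4e^{-|x-y|/\ell}\qquad\text{for all }x,y\in\Lambda .
\end{equation}
\end{defn}

This is a closed condition on $(v_y)_{y\in\Lambda}$. Since it is uniform in $\theta$, it also bounds the propagator between any two times.

\begin{thm}[\textbf{Normal form}]\label{nf}
If $v$ belongs to a regular cell and is $k$-nonresonant for all $k\geq0$, then $\Lambda$ is a barrier for $v$.
\end{thm}

\begin{proof}
The matrix $T_k=\Phi e^{A_0}\cdots e^{A_{k-1}}$ is unitary. By Lemma \ref{step}, it transforms the equation for $H_\Lambda$ into the one for $D_k+P_k$. By Duhamel's formula and \eqref{iterest}, in operator norm,
\[
\big\|U_\Lambda(t;\theta)-T_k(\theta+\omega t)e^{-\ii tD_k}T_k(\theta)^{-1}\big\|\leq|t|\epsilon_k .
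\]
For numerical matrices, the norm $\max_a\sum_be^{|x_a-x_b|/\ell}|X_{ab}|$ is submultiplicative. It equals $1$ for $e^{-\ii tD_k}$, and it is at most $\|X\|_0$ for every value $X(\theta)$ of a matrix function. Since
\[
\|T_k\|_0\|T_k^{-1}\|_0\leq\|\Phi\|_0\|\Phi^*\|_0\exp\Big(2\sum_j\|A_j\|_0\Big)\leq C\ell^3,
\]
we obtain $|U_\Lambda(t;\theta)_{xy}|\leq C\ell^3e^{-|x-y|/\ell}+|t|\epsilon_k$. Now let $k\to\infty$.
\end{proof}

\section{Estimate on the probability}

The aim of this section is the following bound. Note that $|\Lambda|$ may be arbitrarily large while $\epsilon$ is fixed.

\begin{prop}\label{probbar}
Every finite interval $\Lambda$ with $|\Lambda|\geq\ell$ is a barrier with probability at least $\exp(-4|\Lambda|/\ell^3)$.
\end{prop}

We use the Lov\'asz local lemma in the following form.

\begin{lem}\label{lll}
Let $(v_y)_{y\in\Lambda}$ be independent, and let $0<\beta\leq1/2$. Consider countably many events $B$, each determined by the variables in a nonempty set $S_B\subset\Lambda$. Suppose that
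\begin{equation}\label{lllc}
\sum_{B:\ y\in S_B}\PP(B)\,e^{2\beta|S_B|}\leq\beta\qquad\text{for every }y\in\Lambda .
\end{equation}
Then with probability at least $e^{-2\beta|\Lambda|}$ none of the events occurs.
\end{lem}

\begin{proof}
By monotone convergence we may assume that the family is finite. Write $B'\sim B$ if $B'\neq B$ and $S_B\cap S_{B'}\neq\emptyset$. The local lemma \cite[Lemma 5.1.1]{AS16} states the following: if numbers $\xi_B\in[0,1)$ satisfy $\PP(B)\leq\xi_B\prod_{B'\sim B}(1-\xi_{B'})$ for all $B$, then no event occurs with probability at least $\prod_B(1-\xi_B)$.

Take $\xi_B=\PP(B)e^{2\beta|S_B|}\leq1/2$. By \eqref{lllc}, we have $\sum_{B'\sim B}\xi_{B'}\leq\beta|S_B|$ and $\sum_B\xi_B\leq\beta|\Lambda|$. It remains to use $1-\xi\geq e^{-2\xi}$ on $[0,1/2]$.
\end{proof}

\subsection{Moduli of two eigenfunctions}

\begin{lem}\label{moduli}
There are a fixed nonzero polynomial $Q$ in ten variables, and constants $m_1\geq1$, $c_1>0$ depending only on $M$, with the following property. Let $v\in[-M,M]^{10}$ and $|E|,|E'|\leq M+2$. Let $u,u'\in[-1,1]^{\{0,\dots,11\}}$ satisfy
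\begin{equation}\label{two}
u_{x-1}+u_{x+1}=(E-v_x)u_x,\qquad u'_{x-1}+u'_{x+1}=(E'-v_x)u'_x
\end{equation}
for $1\leq x\leq10$. Then
\begin{equation}\label{loj}
\max_x|u_x^2-(u'_x)^2|\geq c_1\Big(|E-E'|\,|Q(v)|\,\max_x|u_x|\Big)^{m_1}.
\end{equation}
\end{lem}

\begin{proof}
Put $p_x(z)=(z-v_x)(z-v_{x+1})-1$ and
\[
Q(v)=\prod_{1\leq x<y\leq10}(v_x-v_y)\ \prod_{x=1}^7\operatorname{Res}_z(p_x,p_{x+2}).
\]
No resultant here vanishes identically, as one sees by taking $v_x=v_{x+1}=0$ and $v_{x+2}=v_{x+3}=5$. So $Q\neq0$.

The admissible $(v,E,E',u,u')$ form a compact semi-algebraic set. On such a set, if $f,g$ are continuous and semi-algebraic and $g$ vanishes wherever $f$ does, then $|f|\geq c_1|g|^{m_1}$ for some $c_1>0$ and some positive integer $m_1$. This is the \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR98}. Hence it is enough to show that $Q(v)=0$ whenever $E\neq E'$, $u\neq0$ and $|u_x|=|u'_x|$ for all $x$.

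We may assume that the $v_x$ are distinct. Let $\bar E=(E+E')/2$. At most one $v_x$ equals $\bar E$, so there is a set $S\subset\{1,\dots,10\}$ of five consecutive sites on which $v_x\neq\bar E$.

First, $u_y\neq0$ for every neighbor $y$ of a site $x\in S$. Indeed, suppose that $u_y=u'_y=0$. Then $u_x\neq0$, since $u\neq0$ cannot have two consecutive zeros. Taking moduli in \eqref{two} gives $|E-v_x|=|E'-v_x|$, that is, $v_x=\bar E$, a contradiction.

So on $S$ and its two adjacent sites, $u$ does not vanish and $u'_y=\sigma_yu_y$ with $\sigma_y=\pm1$. Call a bond $\{y,y+1\}$ \emph{even} if $\sigma_y=\sigma_{y+1}$, and \emph{odd} otherwise. For $x\in S$, the second equation in \eqref{two} reads
\[
\sigma_x\sigma_{x-1}u_{x-1}+\sigma_x\sigma_{x+1}u_{x+1}=(E'-v_x)u_x .
\]
Compare it with the first equation. Two even bonds at $x$ would give $E=E'$, and two odd bonds would give $v_x=\bar E$. Thus exactly one bond $\{x,x^+\}$ at $x$ is even, and adding the equations yields $u_{x^+}=(\bar E-v_x)u_x$. If $\{x,x+1\}\subset S$ is even, this identity at both ends gives $p_x(\bar E)=0$. The four bonds inside $S$ alternate, so they include two even bonds $\{x,x+1\}$ and $\{x+2,x+3\}$. Then $p_x$ and $p_{x+2}$ have the common root $\bar E$, and $Q(v)=0$.
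\end{proof}

We can now define the exponent used in \eqref{par}:
\begin{equation}\label{defm}
m=m_1(22+12\deg Q).
\end{equation}

\subsection{Probability of the regular cells}

\begin{lem}\label{stage1}
The potential is regular with probability at least $\exp(-2|\Lambda|/\ell^3)$.
\end{lem}

\begin{proof}
Let $B_J$ be the event that one of (R1)--(R5) fails in the window $J$. We claim that $\PP(B_J)\leq C\ell^{-10}$.

By \eqref{ks} and Markov's inequality, (R1) fails with probability at most $C\ell^4e^{-\mu\ell/2}$. Cover $[-M-2,M+2]$ by overlapping intervals of length $2\ell^{-20}$ and apply \eqref{minami}. This shows that (R2) fails with probability at most $C\ell^{-20}|J|^2\leq C\ell^{-16}$. Condition (R5) fails with probability at most $C\epsilon|J|\leq\ell^{-10}$.

For (R3), we use the standard bound $C\,t^{1/\deg Q}$ for the Lebesgue measure of $\{|Q|<t\}$ in a fixed cube \cite{CW01}. It shows that, outside an event of probability $C\ell^{-10}$, we have $|Q|\geq\ell^{-12\deg Q}$ on every block of ten consecutive sites of $J$. Assume this and (R2). Apply Lemma \ref{moduli} on a block containing a site where $|u_x|\geq|J|^{-1/2}\geq1/(2\ell)$. By \eqref{defm}, the right side of \eqref{loj} is at least $\ell^{-m}$. So (R3) holds.

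It remains to bound the probability that (R3) holds and (R4) fails. Let $\mathcal E_1<\dots<\mathcal E_{|J|}$ be the eigenvalues of $h_J$. They are analytic in $v$, and $\partial\mathcal E_i/\partial v_y$ is the square of the $i$-th eigenvector at $y$. So on this event there are $i\neq j$, $y\in J$ and $|n|\leq\ell$ such that $f=\mathcal E_i-\mathcal E_j$ satisfies
\begin{equation}\label{sub}
|f+n\cdot\omega|<2\delta_0,\qquad|\partial f/\partial v_y|\geq\eta .
\end{equation}
Fix all variables except $v_y$. The product $\prod_{i',j'}(\mathcal E_{i'}-\mathcal E_{j'}-t)$ is the resultant in $z$ of $\det(z-h_J)$ and $\det(z-t-h_J)$, whose coefficients are affine in $v_y$. It is therefore a polynomial in $v_y$ of degree at most $2|J|$. It is nonzero at $v_y=0$ for all but finitely many $t$. Hence for almost every $t$ the equation $f=t$ has at most $2|J|$ solutions $v_y$. By the area formula, the set of $v_y$ satisfying \eqref{sub} has Lebesgue measure at most $8|J|\delta_0/\eta$. Summing over $i,j,y,n$ gives the bound $C\ell^{8+\nu+m}\delta_0$. This is at most $\ell^{-10}$ by \eqref{room}, since $\delta_0=\epsilon^{9/100}$. The claim is proved.

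The event $B_J$ depends on at most $2\ell^2$ variables, and each site lies in at most $4\ell^4$ windows. So \eqref{lllc} holds with $\beta=\ell^{-3}$, and Lemma \ref{lll} applies.
\end{proof}

\subsection{Probability of the non-resonant conditions}

\begin{lem}\label{stage2}
Let $\cC$ be a regular cell. Conditionally on $v\in\cC$, the potential is $k$-nonresonant for all $k\geq0$ with probability at least $\exp(-2|\Lambda|/\ell^3)$.
\end{lem}

\begin{proof}
Under the conditional law the $v_y$ are independent. By (R5), their densities are bounded by $C\epsilon^{-2}$. Consider $k,n,a,b$ with $\langle n,a,b\rangle\leq K_k$. There are three cases.

\emph{Case 1: $a=b$ and $n\neq0$.} By \eqref{dc}, $|n\cdot\omega|\geq\gamma\epsilon_k^{2\tau/s}\geq\delta_k$.

\emph{Case 2: $a\neq b$ and $\epsilon_k>\epsilon^{100}$.} Then $K_k\leq\ell$, so $|n|\leq\ell$ and $|x_a-x_b|\leq\ell^2$. By Proposition \ref{basis}(iii) and \eqref{iterest}, on all of $\cC$ we have
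\[
|\Delta^{(k)}_{ab}(n)|\geq\tfrac32\delta_0-4\epsilon_0\geq\delta_k .
\]

\emph{Case 3: $a\neq b$ and $\epsilon_k\leq\epsilon^{100}$.} Now $\ell\leq2K_k$ and $\epsilon^{-2}\leq\epsilon_k^{-1/50}$. Put $\rho_k=\ell\ln(1/\delta_k)\geq2\ell$, and let $S$ be the set of sites of $\Lambda$ within distance $\rho_k$ of $\{x_a,x_b\}$. Let $v^S\in\cC$ be equal to $v$ on $S$ and to $v^0$ elsewhere. Changing one coordinate at a time and using \eqref{iterest}, we get
\[
|\lambda^{(k)}_a(v)-\lambda^{(k)}_a(v^S)|\leq\epsilon\sum_{|y-x_a|>\rho_k}\Lip_y\lambda_a^{(k)}\leq e^{-\rho_k/\ell}=\delta_k ,
\]
and the same holds for $b$. Thus $|\Delta_{ab}^{(k)}(n)(v)|\geq\delta_k$ outside the event
\[
B=\big\{v\in\cC:\ |\Delta^{(k)}_{ab}(n)(v^S)|<3\delta_k\big\},
\]
which is determined by the variables in $S_B=S$.

The site $y=y(a,b)$ belongs to $S$. By \eqref{trans}, when the other variables are fixed, the values of $v_y$ for which $B$ occurs form a set of diameter at most $24\delta_k/\eta$. Also $|S|\leq6\rho_k$. With $\beta=\ell^{-3}$, it follows that
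\[
\PP(B\mid\cC)\leq\frac{C\delta_k}{\epsilon^2\eta}\leq CK_k^m\epsilon_k^{2/25},\qquad e^{2\beta|S|}\leq\delta_k^{-12/\ell^2}\leq\epsilon_k^{-1/100}.
\]

Fix $k$ and a site, and count the events whose set $S_B$ contains this site. By Proposition \ref{basis}(i), there are at most $C\ell\rho_k\leq CK_k^3$ choices for the index near the site, $C\ell^2K_k\leq CK_k^3$ choices for the other index, and $CK_k^\nu$ choices for $n$. Since $\epsilon_k=K_k^{-s/2}$, the sum in \eqref{lllc} is at most
\[
\sum_{k:\ \epsilon_k\leq\epsilon^{100}}CK_k^{\,m+\nu+6-7s/200}\leq\sum_{k:\ K_k\geq\ell/2}K_k^{-4}\leq\ell^{-3}.
\]
Lemma \ref{lll} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{probbar}]
There are finitely many cells. By Lemma \ref{stage1}, the regular ones have total probability at least $\exp(-2|\Lambda|/\ell^3)$. In each of them, apply Lemma \ref{stage2} and Theorem \ref{nf}.
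\end{proof}

\section{Proof of the main results}

The first lemma shows that the effects of successive barriers multiply. Nothing is assumed about the potential between them.

\begin{lem}\label{series}
Let $\Lambda_j=[l_j,r_j]$, $1\leq j\leq N$, be barriers of $L$ sites each, with $R<l_1$ and $r_j<l_{j+1}-1$. Put $\vartheta=\ell^4e^{-(L-1)/\ell}$. Then for all $\theta$ and $|t|\leq T$,
\[
\big\|\chi_{\{x>r_N\}}\,U(t;\theta)\,\chi_{\{x\leq R\}}\big\|\leq(4T^2\vartheta)^N .
\]
\end{lem}

\begin{proof}
Take a unit vector supported in $\{x\leq R\}$ as initial datum. For $j\leq N$, let $\psi^{j}$ solve the equation restricted to $(-\infty,r_j]$, and extend it by zero. Let $\psi^{N+1}$ solve the equation on $\Z$. Put
\[
b_j=\sup_{|t|\leq T}|\psi^{j}_{l_j-1}(t)|\quad(j\leq N),\qquad b_{N+1}=\sup_{|t|\leq T}\|\chi_{\{x>r_N\}}\psi^{N+1}(t)\| .
\]
Then $b_1\leq1$. The off-diagonal entries of $H$ are bounded by $2$.

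The restriction of $\psi^{j}$ to $\Lambda_j$ vanishes at $t=0$. It solves the equation for $H_{\Lambda_j}$ with a source of size at most $2b_j$ at the site $l_j$. By \eqref{bar} and Duhamel's formula, $|\psi^{j}_{r_j}(t)|\leq2T\vartheta b_j$ for $|t|\leq T$.

Next, $\psi^{j}$ solves the equation of $\psi^{j+1}$ up to a source of size at most $2|\psi^{j}_{r_j}|$ at the site $r_j+1$. By unitarity, $\|\psi^{j+1}(t)-\psi^{j}(t)\|\leq4T^2\vartheta b_j$. Since $\psi^{j}$ vanishes to the right of $r_j$, we get $b_{j+1}\leq4T^2\vartheta b_j$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $R$ be large in terms of $\ell$, and set
\[
L=\Big\lfloor\frac{\ell^3\ln R}{16}\Big\rfloor,\qquad T=R^{\ell}.
\]
Every $t$ with $|t|^{\epsilon^c}\leq R$ satisfies $|t|\leq T$. Since $\ell$ is large,
\[
4T^2\vartheta\leq C\ell^4R^{2\ell-\ell^2/16}\leq e^{-1}.
\]
The interval $(R,2R]$ contains $N_0=\lfloor R/(L+1)\rfloor$ intervals of $L$ sites, with one site between any two consecutive ones. By Proposition \ref{probbar}, each is a barrier with probability at least $e^{-4L/\ell^3}\geq R^{-1/4}$. These events are independent. Let $N$ be the number of them that occur. By Lemma \ref{series},
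\[
\EE\sup_{\theta,\,|t|\leq T}\big\|\chi_{\{x>2R\}}U(t;\theta)\chi_{\{|x|\leq R\}}\big\|\leq\EE\,e^{-N}\leq\exp\big(-\tfrac12N_0R^{-1/4}\big)\leq\tfrac12e^{-\sqrt R}.
\]
The same argument applies to $\{x<-2R\}$. This proves \eqref{cone}.

Let $Y_R\leq1$ be the random variable under the expectation in \eqref{cone}. Given $t$, let $R_t\geq1$ be the least power of two with $R_t\geq|t|^{\epsilon^c}$. For $R\geq R_t$,
\[
\|\chi_{\{|x|>2R\}}\psi(t)\|^2\leq2Y_R\|\psi(0)\|^2+2\|\chi_{\{|x|>R\}}\psi(0)\|^2 .
\]
Decomposing $\{|x|>2R_t\}$ into dyadic shells, we obtain
\begin{align*}
\sum_x|x|^p|\psi_x(t)|^2\leq{}&(2R_t)^p\|\psi(0)\|^2\\
&+2\sum_{R=1,2,4,\dots}(4R)^p\Big(Y_R\|\psi(0)\|^2+\|\chi_{\{|x|>R\}}\psi(0)\|^2\Big).
\end{align*}
The sum $\sum_RR^pY_R$ has finite expectation by \eqref{cone}. The sum $\sum_RR^p\|\chi_{\{|x|>R\}}\psi(0)\|^2$ is bounded by a constant, depending on $p$, times $\sum_x|x|^p|\psi_x(0)|^2$. Since $R_t\leq2(1+|t|)^{\epsilon^c}$, this proves \eqref{mom}.
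\end{proof}

\begin{proof}[Proof of Corollary \ref{fast}]
Let $\alpha_x(\theta)$ be the real solution of $\omega\cdot\partial_\theta\alpha_x=w_x$ with mean zero. By \eqref{dc}, $|\alpha_x-\alpha_{x+1}|_s\leq A/\gamma$. The substitution $\psi_x=e^{-\ii\alpha_x(\theta+\Omega\omega t)/\Omega}\phi_x$ preserves all the moduli $|\psi_x|$. It leads to \eqref{eq} with frequency $\Omega\omega$, with $W_{xx}=0$, and with
\[
\epsilon W_{xy}=e^{\ii(\alpha_x-\alpha_y)/\Omega}-1\qquad\text{for }|x-y|=1 .
\]
The norm $|\cdot|_s$ is submultiplicative, so $|\epsilon W_{xy}|_s\leq e^{\epsilon/2}-1\leq\epsilon$. The vector $\Omega\omega$ satisfies \eqref{dc} with the same constants. Hence Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ent}]
Let $\PP_L$ be the i.i.d. law $\PP$ conditioned on $[1,L]$ being a barrier. By Proposition \ref{probbar}, its relative entropy with respect to $\PP$ is at most $4L/\ell^3$. Let $\overline\PP_L$ be the average of the $L$ translates of $\PP_L$ that bring a site of $[1,L]$ to the origin. Relative entropy is convex, and it is superadditive over disjoint sets of sites because $\PP$ is a product measure. So the marginal of $\overline\PP_L$ on any $N$ consecutive sites has relative entropy at most $4N/\ell^3$. By lower semicontinuity, the same holds for any weak limit point $\PP_\infty$ as $L\to\infty$. This limit is shift invariant, and $4/\ell^3\leq4\epsilon^{3c}$.

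Fix $t,\theta,x,y$. By the Dyson series, $U_\Lambda(t;\theta)_{xy}\to U(t;\theta)_{xy}$ uniformly in $v$ as $\Lambda\uparrow\Z$. In particular the limit is continuous on $[-M,M]^\Z$. Under $\overline\PP_L$, with probability tending to one, the origin lies in a barrier at distance at least $\sqrt L$ from its ends. Hence \eqref{bar} gives $|U(t;\theta)_{xy}|\leq\ell^4e^{-|x-y|/\ell}$ for $\PP_\infty$-almost every $v$. Taking a countable dense set of $(t,\theta)$ and using continuity finishes the proof.
\end{proof}

\begin{thebibliography}{AGKMD15}

\bibitem[AGKMD15]{AGKMD15}
K.~Agarwal, S.~Gopalakrishnan, M.~Knap, M.~M\"uller, and E.~Demler.
Anomalous diffusion and Griffiths effects near the many-body localization transition.
{\em Phys. Rev. Lett.}, 114:160401, 2015.

\bibitem[And58]{And58}
P.~W. Anderson.
Absence of diffusion in certain random lattices.
{\em Phys. Rev.}, 109:1492--1505, 1958.

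\bibitem[AS16]{AS16}
N.~Alon and J.~H. Spencer.
{\em The Probabilistic Method}. Wiley, fourth edition, 2016.

\bibitem[AW15]{AW15}
M.~Aizenman and S.~Warzel.
{\em Random Operators}, volume 168 of {\em Graduate Studies in Mathematics}. American Mathematical Society, 2015.

\bibitem[BBM14]{BBM14}
P.~Baldi, M.~Berti, and R.~Montalto.
KAM for quasi-linear and fully nonlinear forced perturbations of Airy equation.
{\em Math. Ann.}, 359:471--536, 2014.

\bibitem[BCR98]{BCR98}
J.~Bochnak, M.~Coste, and M.-F. Roy.
{\em Real Algebraic Geometry}. Springer, 1998.

\bibitem[BG01]{BG01}
D.~Bambusi and S.~Graffi.
Time quasi-periodic unbounded perturbations of Schr\"odinger operators and KAM methods.
{\em Comm. Math. Phys.}, 219:465--480, 2001.

\bibitem[BW04]{BW04}
J.~Bourgain and W.-M. Wang.
Anderson localization for time quasi-periodic random Schr\"odinger and wave equations.
{\em Comm. Math. Phys.}, 248:429--466, 2004.

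\bibitem[BW07]{BW07}
J.~Bourgain and W.-M. Wang.
Diffusion bound for a nonlinear Schr\"odinger equation.
In {\em Mathematical Aspects of Nonlinear Dispersive Equations}, volume 163 of {\em Ann. of Math. Stud.}, pages 21--42. Princeton Univ. Press, 2007.

\bibitem[CSZ21]{CSZ21}
H.~Cong, Y.~Shi, and Z.~Zhang.
Long-time Anderson localization for the nonlinear Schr\"odinger equation revisited.
{\em J. Stat. Phys.}, 182:10, 2021.

\bibitem[CW01]{CW01}
A.~Carbery and J.~Wright.
Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$.
{\em Math. Res. Lett.}, 8:233--248, 2001.

\bibitem[DGHP24]{DGHP24}
W.~De~Roeck, L.~Giacomin, F.~Huveneers, and O.~Pro\'sniak.
Absence of normal heat conduction in strongly disordered interacting quantum chains.
arXiv:2408.04338, 2024.

\bibitem[DH17]{DH17}
R.~Ducatez and F.~Huveneers.
Anderson localization for periodically driven systems.
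{\em Ann. Henri Poincar\'e}, 18:2415--2446, 2017.

\bibitem[GMP77]{GMP77}
I.~Goldsheid, S.~Molchanov, and L.~Pastur.
A pure point spectrum of the stochastic one-dimensional Schr\"odinger operator.
{\em Funct. Anal. Appl.}, 11:1--8, 1977.

\bibitem[HDBF16]{HDBF16}
H.~Hatami, C.~Danieli, J.~D. Bodyfelt, and S.~Flach.
Quasiperiodic driving of Anderson localized waves in one dimension.
{\em Phys. Rev. E}, 93:062205, 2016.

\bibitem[Klo11]{Klo11}
F.~Klopp.
Decorrelation estimates for the eigenlevels of the discrete Anderson model in the localized regime.
{\em Comm. Math. Phys.}, 303:233--260, 2011.

\bibitem[KS80]{KS80}
H.~Kunz and B.~Souillard.
Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires.
{\em Comm. Math. Phys.}, 78:201--246, 1980.

\bibitem[Min96]{Min96}
N.~Minami.
Local fluctuation of the spectrum of a multidimensional Anderson tight binding model.
{\em Comm. Math. Phys.}, 177:709--725, 1996.

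\bibitem[Sch15]{Sch15}
J.~Schenker.
Diffusion in the mean for an ergodic Schr\"odinger equation perturbed by a fluctuating potential.
{\em Comm. Math. Phys.}, 339:859--901, 2015.

\bibitem[SW03]{SW03}
A.~Soffer and W.-M. Wang.
Anderson localization for time periodic random Schr\"odinger operators.
{\em Comm. Partial Differential Equations}, 28:333--347, 2003.

\bibitem[WZ09]{WZ09}
W.-M. Wang and Z.~Zhang.
Long time Anderson localization for the nonlinear random Schr\"odinger equation.
{\em J. Stat. Phys.}, 134:953--968, 2009.

\bibitem[YI20]{YI20}
H.~S. Yamada and K.~S. Ikeda.
Presence and absence of delocalization-localization transition in coherently perturbed disordered lattices.
arXiv:2011.07475, 2020.

\bibitem[YI22]{YI22}
H.~S. Yamada and K.~S. Ikeda.
Localization and delocalization properties in quasi-periodically driven one-dimensional disordered system.
arXiv:2202.08582, 2022.

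\end{thebibliography}

\end{document}
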